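\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{A Flexibility Result for Shape-Memory Crystals and Random Polycrystals with Four Degrees of Freedom in the Geometrically Linear Theory of Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study volume-preserving martensitic transformations whose wells span four dimensions. This is one more than in the rigid four-well model of crossing twins, and one less than in the full cubic-to-orthorhombic transformation. For single crystals with pairwise compatible wells, four is exactly the number at which affine boundary data can be met without stress. For the cubic-to-orthorhombic transformation this means that five variants are necessary and sufficient.

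Our main result concerns polycrystals. With four degrees of freedom, the Taylor estimate of Bhattacharya and Kohn predicts no recoverable strain. We prove that a Poisson--Voronoi polycrystal with independent orientations nevertheless recovers every small deviatoric strain, almost surely. The same theorem shows that any four independent slip systems accommodate an arbitrary isochoric flow of such a polycrystal, although the von Mises criterion asks for five.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Single Crystal Setting}

In the geometrically linear theory, a martensitic transformation is described by a finite set $K$ of strains. A displacement $u$ is stress-free if $e(u):=\frac12(\nabla u+\nabla u^t)\in K$ almost everywhere. Up to a common factor, the wells of the cubic-to-orthorhombic transformation are
\[
e^{(1,2)}=\begin{pmatrix}1&\pm\delta&0\\ \pm\delta&1&0\\0&0&-2\end{pmatrix},\
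e^{(3,4)}=\begin{pmatrix}1&0&\pm\delta\\0&-2&0\\ \pm\delta&0&1\end{pmatrix},\
e^{(5,6)}=\begin{pmatrix}-2&0&0\\0&1&\pm\delta\\0&\pm\delta&1\end{pmatrix},
\]
with $\delta\neq0$. They belong to the five-dimensional space $\Sym_0$ of traceless symmetric matrices. They are also \emph{pairwise compatible}: each difference has the form $b\odot n:=\frac12(b\otimes n+n\otimes b)$.

The known results can be ordered by $d:=\dim\conv K$, which we call the number of degrees of freedom.
\begin{itemize}
\item The cubic-to-tetragonal transformation has $d=2$. Its stress-free states are locally laminates \cite{DM}, and this is stable under small energy perturbations \cite{CO}.
\item The first four wells above have $d=3$. R\"uland \cite{R} proved rigidity of crossing twins for them in a two-dimensional model with surface energy. R\"uland and Simon \cite{RS} showed that all periodic stress-free states in three dimensions are laminates or crossing twins.
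\item All six wells together have $d=5$. Convex integration then produces stress-free states for all affine data in the interior of $\conv K$ \cite{R2,RZZ}.
\end{itemize}
Our first result locates the transition between these regimes for the Dirichlet problem.

\begin{thm}\label{thm:1}
Let $K\subset\Sym_0$ be finite and pairwise compatible, and let $\Omega\subset\R^3$ be open, bounded and non-empty. Let $A\in\conv K\setminus K$, and let $F$ be the smallest face of $\conv K$ containing $A$. Then
\[
e(u)\in K\ \text{ a.e.\ in }\Omega,\qquad u\in Ax+H^1_0(\Omega;\R^3)
\]
has a solution if and only if $\dim F\geq4$.
\end{thm}

The six wells above are affinely independent. Hence a mixture $\sum\theta_ie^{(i)}$ of several variants can be prescribed on the boundary without stress precisely when at least five of the $\theta_i$ are positive.

\subsection{The Setting of Polycrystals}

Most shape-memory alloys are used as polycrystals, so one wants to know how much of this flexibility survives the constraints between grains. Suppose that $K$ is pairwise compatible and that the austenite strain $0$ lies in the relative interior of $S:=\conv K$. Then $S$ is the set of strains which a single crystal can recover \cite{B}. A grain with orientation $R\in SO(3)$ recovers $RSR^t$.

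Imposing the same strain in every grain gives the Taylor estimate
\[
T=\bigcap_{R\in SO(3)}RSR^t
\]
for the recoverable strains of a polycrystal. Since rotations act irreducibly on $\Sym_0$, we have $T=\{0\}$ whenever $d<5$.

Bhattacharya and Kohn \cite{BK1,BK2} proposed $T$ as a guide to actual behavior: a material with $T=\{0\}$ should lose its shape memory as a polycrystal, unless the texture is special. They proved such a statement for a planar two-variant material, which lacks exactly one deviatoric mode (see also \cite{KN}). Computations for Voronoi polycrystals in a scalar planar model support the Taylor estimate as well \cite{BS}.

In plasticity the same count is the von Mises criterion of five independent slip systems \cite{vM}. There, Hutchinson \cite{H} predicted from the self-consistent approximation that four systems suffice for hexagonal crystals. We know of no proof of this. The closest rigorous result we know is due to Garroni and Kohn \cite{GK}, who found the Taylor bound to be far from optimal in a scalar three-dimensional model. In the geometrically nonlinear theory the Taylor set has a small interior \cite{DK,BG}, which disappears under linearization.

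We show that for $d=4$ the Taylor estimate fails for typical textures. Fix a four-dimensional subspace
\[
V=\{e\in\Sym_0:\ B:e=0\},\qquad B\in\Sym_0\setminus\{0\}.
\]
Rescaling $B$ or adding a multiple of the identity does not change $V$. So there are two cases.
\begin{itemize}
\item \emph{Case I:} $B$ has distinct eigenvalues $\lambda_1,\lambda_2,\lambda_3$. Its \emph{axes} are its unit eigenvectors $c_1,c_2,c_3$.
\item \emph{Case II:} $B=c\otimes c$ with $|c|=1$. Its only \emph{axis} is $c$.
\end{itemize}

\begin{defi}
A \emph{polycrystal} is a locally finite, face-to-face tessellation of $\R^3$ by bounded open convex polyhedra (grains) in which each edge belongs to exactly three grains, together with an orientation $R_G\in SO(3)$ for each grain $G$. Grains which share a face are \emph{neighbors}.

We put $R(x):=R_G$ for $x\in G$ and $B_G:=R_GBR_G^t$. The axes of $G$ are those of $B_G$. The polycrystal is \emph{non-degenerate} if the following hold.
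\begin{itemize}
\item[(N1)] If $G$ and $H$ share a face with normal $n$, then $n,B_Gn,B_Hn$ are linearly independent.
\item[(N2)] No segment between two vertices of a grain is parallel or orthogonal to an axis of that grain.
\item[(N3)] In Case II, the axes of the three grains around any edge are linearly independent.
\end{itemize}
\end{defi}

Each condition says that a non-trivial real analytic function of one, two or three orientations does not vanish. For (N1), choose $R_G$ so that $n$ is not an eigenvector of $B_G$, and obtain $R_H$ by a further quarter turn about $n$. Thus independent orientations with absolutely continuous laws are almost surely non-degenerate.

\begin{thm}\label{thm:2}
For every periodic non-degenerate polycrystal there is a constant $C$ with the following property. For each $A\in\Sym_0$ there is a Lipschitz map $u$ such that $u-Ax$ is periodic and
\[
R^te(u)R\in V,\qquad |e(u)|\leq C|A|\qquad\text{a.e.}
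\]
\end{thm}

A random polycrystal contains arbitrarily large and almost degenerate clusters of grains. Our main result states that a uniform strain bound holds in spite of them.

\begin{thm}\label{thm:3}
Let the grains be the Voronoi cells of a Poisson process of unit intensity. Let the orientations be independent of each other and of the grains, with a common law which is absolutely continuous with respect to Haar measure. Then there is a deterministic constant $C$ such that, almost surely, the following hold for all $A\in\Sym_0$.
\begin{enumerate}
\item There is a locally Lipschitz map $u:\R^3\to\R^3$ with
\[
R^te(u)R\in V,\quad |e(u)|\leq C|A|\quad\text{a.e.},\qquad u(x)=Ax+O(|x|^{1/3})\ \text{ as }|x|\to\infty.
\]
\item Let $K\subset V$ be finite and pairwise compatible, with $\{e\in V:|e|<\rho\}\subset\conv K$. If $|A|<\rho/C$, there is $u\in H^1_{loc}(\R^3;\R^3)$ with
\[
R^te(u)R\in K\quad\text{a.e.},\qquad u(x)=Ax+O(|x|^{1/3})\ \text{ as }|x|\to\infty.
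\]
\end{enumerate}
\end{thm}

In (2), we may cut off $u-Ax$ in a layer of width $N^{1/3}$ at the boundary of a ball of radius $N$. This gives boundary values $Ax$ at an elastic energy $\int\dist^2(R^te(u)R,K)=O(N^{7/3})$, which is negligible compared with the volume. So the homogenized energy vanishes on a neighborhood of $0$ in $\Sym_0$, while $T=\{0\}$.

An example is the volume-preserving hexagonal-to-monoclinic transformation without stretch along the hexagonal axis. Its wells are
\[
\begin{pmatrix}\cos2\phi&\sin2\phi&\delta\cos\phi\\ \sin2\phi&-\cos2\phi&\delta\sin\phi\\ \delta\cos\phi&\delta\sin\phi&0\end{pmatrix},\qquad \phi=\frac{j\pi}{3},\quad j=1,\dots,6,\quad\delta\neq0.
\]
Any two are mirror images of each other and hence compatible. Their mean is zero, and they span $V=\{e\in\Sym_0:e_{33}=0\}$. The same space is spanned by basal and prismatic slip. Reading $u$ as a velocity, part (1) therefore confirms Hutchinson's prediction, with bounded slip rates, and extends it to any four independent slip systems.

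We prove no converse for polycrystals. In particular, we leave open whether a random polycrystal of the four-well model ($d=3$) recovers any strain. Cubic symmetry allows only $d\in\{2,3,5\}$ for a complete set of variants, so the martensites covered by Theorem \ref{thm:3} have a non-cubic parent phase.

\section{The Proofs}

The constraint $e(u)\in V$ consists of two equations for three unknown functions,
\begin{equation}\label{eq:system}
\dv u=0,\qquad B:e(u)=0.
\end{equation}
For every scalar function $\varphi$ it is solved by $\mathcal L_B\varphi:=\nabla\times(B\nabla\varphi)$. In the eigenbasis of $B$,
\[
\mathcal L_B\varphi=(\mu_1\partial_2\partial_3\varphi,\ \mu_2\partial_1\partial_3\varphi,\ \mu_3\partial_1\partial_2\varphi),\qquad
\mu=(\lambda_3-\lambda_2,\ \lambda_1-\lambda_3,\ \lambda_2-\lambda_1).
\]
In Case II, \eqref{eq:system} is also solved by $c\times\nabla q$ for any $q$, and by $hc$ for any $h$ with $\partial_ch=0$.

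\subsection{Proof of the First Result}

We first show that three degrees of freedom allow no localized solution.

\begin{lem}\label{lem:rigid}
Let $W\subset\Sym_0$ be a subspace with $\dim W\leq3$. If $v\in H^1(\R^3;\R^3)$ and $e(v)\in W$ a.e., then $v=0$.
\end{lem}

\begin{proof}
Choose a two-dimensional subspace of $\Sym_0$ orthogonal to $W$. The determinant is odd, so this subspace contains a singular matrix $B_1\neq0$. Being traceless, $B_1$ has distinct eigenvalues. Complete it to a basis $B_1,B_2$, and work in the eigenbasis of $B_1$, with $\mu$ defined by $B_1$.

The Fourier transform $\hat v(k)$ is orthogonal to $k$, $B_1k$ and $B_2k$. So it suffices to show that the polynomial
\[
(k\times B_1k)\cdot B_2k=\mu_1k_2k_3(B_2k)_1+\mu_2k_1k_3(B_2k)_2+\mu_3k_1k_2(B_2k)_3
\]
is not identically zero. Suppose it is. For distinct $i,j,l$ the coefficient of $k_j^2k_l$ is $\mu_i(B_2)_{ij}$, so $B_2$ is diagonal. The coefficient of $k_1k_2k_3$ shows that its diagonal is orthogonal to $\mu=(1,1,1)\times(\lambda_1,\lambda_2,\lambda_3)$. Thus $B_2$ is a combination of $B_1$ and the identity, a contradiction.
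\end{proof}

For the converse we insert the potential $\mathcal L_B$ into the Baire category method of \cite{K}.

\begin{lem}\label{lem:ci}
Let $K\subset\Sym_0$ be finite and pairwise compatible with $\dim\conv K\geq4$, and let $S^\circ$ be the relative interior of $\conv K$. Let $\Omega$ be open and bounded, and let $u_0\in C^1(\Omega;\R^3)$ satisfy $e(u_0)\in S^\circ$ in $\Omega$. Then there is $v\in H^1_0(\Omega;\R^3)$ with $|v|\leq1$ and $e(u_0+v)\in K$ a.e.
\end{lem}

\begin{proof}
Let $W$ be the span of $K-K$.

\textbf{Step 1:} \emph{Twin directions.} Let $D=b\odot n\neq0$ be a difference of two wells. Choose $B\in\Sym_0\setminus\{0\}$ orthogonal to $W$ if $\dim W=4$, and orthogonal to $D$ otherwise. Then $e(\mathcal L_B\varphi)\in W$ for every $\varphi$, and $b\cdot n=b\cdot Bn=0$. We claim that $D$ is a limit of matrices $t(k\times Bk)\odot k$.

If $n$ is not an eigenvector of $B$, then $b$ is parallel to $n\times Bn\neq0$ and we take $k=n$. The case in which $b$ is not an eigenvector is symmetric. Otherwise $m=b\times n$ is a third eigenvector. After exchanging $b$ and $n$ if necessary, the eigenvalues of $m$ and $n$ differ. For $k=n+sm$ with $s\neq0$, the vector $k\times Bk$ is then a non-zero multiple of $b$, and we let $s\to0$.

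\textbf{Step 2:} \emph{Perturbation.} Let $X_0:=\{v\in C_c^\infty(\Omega;\R^3):e(u_0+v)\in S^\circ\text{ in }\Omega\}$. We claim that for each $v\in X_0$ there are $w_h$ with $v+w_h\in X_0$, $w_h\to0$ uniformly as $h\to0$, and
\begin{equation}\label{eq:pert}
\liminf_{h\to0}\int_\Omega|e(w_h)|^2\geq c_K\int_\Omega\dist^2(e(u_0+v),K),
\end{equation}
where $c_K>0$ depends only on $K$.

Fix $x_0\in\Omega$ and write $E:=e(u_0+v)(x_0)$ as a convex combination of all wells with positive weights. Let $\theta\geq\theta'$ be the two largest weights, and let $D$ be the difference of the corresponding wells. Then $\dist(E,K)\leq C\theta'$, and the segment with endpoints $E\pm\frac12\theta'D$ lies in $S^\circ$.

By Step 1, choose $t,k$ with $D':=t(k\times Bk)\odot k$ close to $\frac12\theta'D$. Take a cut-off $0\leq\zeta\leq1$ in a small ball around $x_0$, equal to one on half of its volume. The field $w_h=\mathcal L_B(\zeta th^3\sin(k\cdot x/h))$ is $O(h)$. Its strain lies in $W$ and equals $-\zeta\cos(k\cdot x/h)D'+O(h)$. By continuity, $v+w_h\in X_0$ if the ball and $h$ are small. Summing over finitely many disjoint such balls which nearly exhaust $\Omega$ gives \eqref{eq:pert}.

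\textbf{Step 3:} \emph{Conclusion.} Let $X$ be the closure of $X_0$ in the supremum norm. By Korn's inequality, $X\subset H^1_0$. The map $e:X\to L^2$ is a pointwise limit of its mollifications, which are continuous. So its points of continuity are dense.

Let $v$ be such a point with $|v|\leq1$, and let $X_0\ni v_j\to v$. Then $e(v_j)\to e(v)$ in $L^2$. The same holds for sufficiently small perturbations of the $v_j$ from Step 2. Hence \eqref{eq:pert} forces $\dist(e(u_0+v),K)=0$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
If $\dim F\geq4$, apply Lemma \ref{lem:ci} to $K\cap F$ and $u_0=Ax$. Conversely, the strain of a solution has mean $A$, so it lies in the face $F$ almost everywhere. If $\dim F\leq3$, Lemma \ref{lem:rigid} applied to the zero extension of $u-Ax$ gives $u=Ax$. This contradicts $A\notin K$.
\end{proof}

\subsection{Extension from the Grain Boundary}

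In this section we identify boundary values which a single grain can accommodate. We integrate the data along planar sections to obtain the jet of a potential on the boundary, and then apply Whitney's extension theorem. No condition beyond continuity is needed at the edges.

Let $H$ be a grain with outer normal $n$, and let $c$ be one of its axes. By (N2), no edge is orthogonal to $c$. We call a function on $\partial H$ \emph{regular} if it is continuous, smooth on each closed face, and zero near the vertices. A \emph{bump} is a smooth function with compact support in an open face.

For a function $f$ on $\partial H$, define its \emph{marginal} $\mathcal M_cf$ on the open interval $I_c:=\{c\cdot x:x\in H\}$ by
\[
\int_{I_c}\mathcal M_cf(s)\,\vartheta(s)\,ds=\int_{\partial H}f(x)\,\vartheta(c\cdot x)\,d\mathcal H^2\qquad\text{for all }\vartheta\in C(\R).
\]
We use three facts.
\begin{itemize}
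\item[(M1)] If $f$ is smooth on each closed face and vanishes near the vertices, then $\mathcal M_cf\in C_c^\infty(I_c)$. Indeed, the level lines of $c\cdot x$ cross the edges transversally, and the extreme levels are attained only at vertices.
\item[(M2)] Every $m\in C_c^\infty(I_c)$ is the marginal of a finite sum of bumps. Indeed, each level $s\in I_c$ meets an open face, so some bump $\phi$ has $\mathcal M_c\phi>0$ near $s$. If $m$ is supported there, it is the marginal of $\phi(x)\,(m/\mathcal M_c\phi)(c\cdot x)$. A partition of unity gives the general case.
\item[(M3)] If $\phi$ is a bump and $\tau$ is tangent to its face, then $\mathcal M_c(\partial_\tau\phi)=(\tau\cdot c)(\mathcal M_c\phi)'$.
\end{itemize}

Here and in the next section, all cut-offs and partitions of unity are fixed once the neighborhoods of the vertices on which the data vanish are fixed. The constructions are then linear in the data and lose only finitely many derivatives.

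\begin{lem}\label{lem:jet}
Let $p:\partial H\to c^\perp$ be regular with $\mathcal M_c(p\cdot(c\times n))=0$. Then there are $q:\partial H\to\R$ and $P:\partial H\to\R^3$, continuous and smooth on each closed face, such that $P-p$ is parallel to $c$ and $dq=P\cdot dx$ on each face.
\end{lem}

\begin{proof}
The section $\Gamma_s:=\partial H\cap\{c\cdot x=s\}$ is a closed polygon with unit tangent $c\times n/|c\times n|$. By the coarea formula, the hypothesis means that $\oint_{\Gamma_s}p\cdot dx=0$ for all $s\in I_c$.

For $s$ in a short interval, choose a base point on $\Gamma_s$ which moves affinely within one open face. Integrate $p\cdot dx$ along $\Gamma_s$ from this point. The resulting function is single-valued and continuous. It is smooth on each closed face, because the sections cross the edges transversally and $p$ vanishes near the vertices. Near a vertex it is a smooth function of $s$ alone. For $s$ near the endpoints of $I_c$ we take the function $0$. Gluing with a partition of unity in $s$, we obtain $q$ with $dq=p\cdot dx$ along all sections.

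On a face, take a tangent vector $\tau$ with $\tau\cdot c\neq0$ and set
\[
P:=p+\frac{\partial_\tau q-p\cdot\tau}{c\cdot\tau}\,c.
\]
Then $dq=P\cdot dx$ holds in the directions $\tau$ and $c\times n$, hence on the whole face. In particular, $P$ does not depend on $\tau$. On an edge we may take $\tau$ along the edge for both adjacent faces, so $P$ is continuous.
\end{proof}

\begin{lem}\label{lem:ext}
Let $\psi:\partial H\to\R^3$ be regular. With the axes of $H$, assume that
\begin{align}
&\mathcal M_{c_i}\big(\psi\cdot(B_H-\lambda_i)n\big)=0\quad\text{for }i=1,2,3&&\text{in Case I},\label{eq:cI}\\
&\psi\cdot c=0\quad\text{and}\quad\mathcal M_c(\psi\cdot n)=0&&\text{in Case II}.\label{eq:cII}
\end{align}
Then $\psi$ extends to a Lipschitz map $w$ on $\overline H$ with $\dv w=B_H:e(w)=0$. Moreover, $|w|+|\nabla w|+\dist(\cdot,\partial H)|D^2w|$ is bounded by finitely many derivatives of $\psi$ on the faces.
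\end{lem}

\begin{proof}
We use Whitney's theorem \cite[Chapter VI]{St} in the following form. Consider a bounded jet of order $k$ on a compact set, whose Taylor remainders of order $j\leq k$ are $O(|x-y|^{k+1-j})$. It is the jet of a $C^{k,1}$ function, with controlled norm. This extension is smooth off the set, and its derivatives of order $k+2$ are bounded by a multiple of the inverse distance to the set.

Any two points $x,y\in\partial H$ are joined in $\partial H$ by a polygonal path of length at most $C|x-y|$. So the remainder estimates hold as soon as the top-order part of the jet is Lipschitz and each lower-order part has the next one as its derivative along the faces.

\emph{Case II.} Put $p:=\psi\times c$. Then $c\times p=\psi$ and $p\cdot(c\times n)=-\psi\cdot n$. Lemma \ref{lem:jet} gives a jet $(q,P)$ of order one. Extend it to $q\in C^{1,1}$ and put $w:=c\times\nabla q$. On $\partial H$ we have $w=c\times P=\psi$.

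\emph{Case I.} Use the axes as positively oriented coordinates. For $\{i,j,l\}=\{1,2,3\}$ put
\[
p_i:=\frac{\psi_l}{\mu_l}c_j+\frac{\psi_j}{\mu_j}c_l .
\]
Then
\[
p_1\cdot(c_1\times n)=\frac{n_2\psi_2}{\mu_2}-\frac{n_3\psi_3}{\mu_3}=\frac{\psi\cdot(B_H-\lambda_1)n}{\mu_2\mu_3},
\]
and similarly for $i=2,3$. Lemma \ref{lem:jet} gives pairs $(q_i,P_i)$. The matrix $Q_{ij}:=P_i\cdot c_j$ has off-diagonal entries $Q_{ij}=\psi_l/\mu_l$, so it is symmetric.

Hence the continuous one-form $\sum q_i\,dx_i$ is closed on each face. Since $\partial H$ is simply connected, this form has a primitive $\varphi$. Now $(\varphi,(q_i),Q)$ is a jet of order two. Extend it to $\varphi\in C^{2,1}$ and put $w:=\mathcal L_{B_H}\varphi$. On $\partial H$ we have $w_l=\mu_lQ_{ij}=\psi_l$.
\end{proof}

\subsection{Local Correctors and Proof of the Second Result}

The key step is to show that a violation of the constraint in one grain can be repaired within two layers of neighbors. By Lemma \ref{lem:ext}, this is a problem about displacements of the faces. Condition (N1) lets us change the marginals on one side of a face without changing those on the other.

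Let $N_2(G)$ be the closure of the union of $G$, its neighbors, and their neighbors.

\begin{prop}\label{prop:corr}
Let $G$ be a grain of a non-degenerate polycrystal, and let $O$ be a neighborhood of its vertices. There is $M\in\mathbb N$ with the following property. For every $g\in C^\infty(\R^3)$ which vanishes on $O$, there is a Lipschitz map $w$, supported in $N_2(G)$, such that
\[
\dv w=0,\qquad B_G:e(w)=g\ \text{ in }G,\qquad B_H:e(w)=0\ \text{ in every grain }H\neq G,
\]
and such that in every grain $H$
\[
|w|+|\nabla w|+\dist(\cdot,\partial H)|D^2w|\leq M\|g\|_{C^M(\R^3)}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{There is a smooth $w_0$ with $\dv w_0=0$ and $B_G:e(w_0)=g$ which vanishes near the vertices of $G$.}

Use the eigenbasis of $B_G$, with $c=c_3$ in Case II. Solve $(\lambda_3-\lambda_1)\partial_1\partial_3\chi=g$ by integration and put $w_0:=(-\partial_3\chi,0,\partial_1\chi)$. Around each vertex choose a small coordinate cube contained in $O$. On this cube $w_0$ solves the homogeneous system.

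In Case I, the homogeneous system says that the three functions $\partial_iw_{0,i}/\mu_i$ coincide. Choose $\varphi$ with $\partial_1\partial_2\partial_3\varphi$ equal to their common value. The $i$-th component of $w_0-\mathcal L_{B_G}\varphi$ is then independent of $x_i$. It can be removed by adding a function of the other two variables to $\varphi$, which does not affect the other components. So $w_0=\mathcal L_{B_G}\varphi$ on the cube. We subtract $\mathcal L_{B_G}(\zeta\varphi)$, where the cut-off $\zeta$ equals one near the vertex.

In Case II, $w_0\cdot c=h(x_1,x_2)$ on the cube. By (N2), we may assume that the cubes have disjoint projections along $c$. Subtracting $\zeta(x_1,x_2)h(x_1,x_2)c$ for each vertex, we achieve $w_0\cdot c=0$ near all vertices. There $w_0=c\times\nabla q$ for some $q$, and we subtract $c\times\nabla(\zeta q)$ with a further cut-off.

\textbf{Step 2:} \emph{Reduction to the faces.} It suffices to find a field $\psi$ on the union of all faces, vanishing on the boundaries of grains outside $N_2(G)$, with two properties:
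\begin{itemize}
\item $\psi-w_0$ satisfies the hypotheses of Lemma \ref{lem:ext} on $\partial G$;
\item $\psi$ satisfies them on $\partial H$ for each $H\neq G$.
\end{itemize}
Indeed, we then extend these data into the grains and add $w_0$ in $G$. The resulting map equals $\psi$ on both sides of each face, so it is Lipschitz. Its bounds follow from Lemma \ref{lem:ext}.

\textbf{Step 3:} \emph{Construction of $\psi$ in Case I.} We use only bumps on the faces of $G$. Put $m_i:=\mathcal M_{c_i}(w_0\cdot(B_G-\lambda_i)n)$. By (M1), $m_i\in C_c^\infty(I_{c_i})$, and by the divergence theorem $\int m_i=\int_Gg$ for $i=1,2,3$. We must produce these three marginals for $G$, and zero marginals for every neighbor.

Consider a face between $G$ and $H$, with $n$ the outer normal of $G$. Write $B:=B_G$ and $B':=B_H$, and let $c_i'$ be the axes of $H$. Set
\[
b_i:=(B-\lambda_i)n,\qquad b_i':=(B'-\lambda_i)n .
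\]
By (N1) there is $a\in\R^3$ with $a\cdot n=a\cdot B'n=0$ and $a\cdot Bn=1$. Thus $a\cdot b_i=1$ and $a\cdot b'_i=0$ for all $i$. Take a bump $\phi$ with $\int\phi=\int_Gg$. The field $\phi a$ contributes $\mathcal M_{c_i}\phi$ to the marginals of $G$ and nothing to those of $H$. It therefore remains to produce marginals of mean zero.

We claim that the six functionals
\[
T\mapsto b_i\cdot Tc_i,\qquad T\mapsto b_i'\cdot Tc_i'
\]
are linearly independent on the six-dimensional space $\{T\in\R^{3\times3}:Tn=0\}$. Suppose a combination with coefficients $\xi_i,\xi_i'$ vanishes, and put $\xi:=\sum\xi_ic_i$ and $\xi':=\sum\xi_i'c_i'$. Then the matrix
\[
Bn\otimes\xi+B'n\otimes\xi'-n\otimes(B\xi+B'\xi')
\]
annihilates $n^\perp$. By (N1), the vectors $\xi$, $\xi'$ and $B\xi+B'\xi'$ are all multiples of $n$. Writing $\xi=tn$ and $\xi'=t'n$ and using (N1) again, we get $t=t'=0$. This proves the claim.

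Let $T_i$ be the matrix on which $T\mapsto b_i\cdot Tc_i$ equals one and the other five functionals vanish. Since $T_in=0$, the field $T_i\nabla\phi$ is well defined for a bump $\phi$. By (M3), it contributes $(\mathcal M_{c_i}\phi)'$ to the $i$-th marginal of $G$, and nothing to the other five marginals.

This applies to every face of $G$. A function in $C_c^\infty(I_{c_i})$ of mean zero has a primitive in the same space, so (M2) completes the construction.

\textbf{Step 4:} \emph{Construction of $\psi$ in Case II.} Write $c_H$ for the axis of a grain $H$. We first match the axial components.

Let $Z$ be the compact set obtained from $\partial G$ by removing small balls around the vertices on which $w_0=0$. A point $y\in Z$ lies on the boundary of one or two other grains, which are neighbors of $G$. By (N1) and (N3), their axes together with $c_G$ are linearly independent. So there is a vector $a_y$ with $a_y\cdot c_G=1$ which is orthogonal to these other axes.

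Glue the vectors $a_y$ by a partition of unity on small balls, each meeting only the grains at its center and containing no vertex. This gives $a\in C_c^\infty(\R^3;\R^3)$ with $a\cdot c_G=1$ on $Z$ and $a\cdot c_H=0$ on $\overline H$ for all $H\neq G$. The field $\psi^0:=(w_0\cdot c_G)a$ vanishes near all vertices, and it meets the first requirement in \eqref{eq:cII} for every grain.

The defects in the second requirement are
\[
m_G:=\mathcal M_{c_G}((\psi^0-w_0)\cdot n_G),\qquad m_H:=\mathcal M_{c_H}(\psi^0\cdot n_H)\quad(H\neq G),
\]
where $n_H$ is the outer normal of $H$. They vanish except for $G$ and its neighbors, and the divergence theorem gives $\sum_H\int m_H=0$.

On a face between two grains $H$ and $H'$, (N1) allows us to add the field
\[
\phi\ \frac{c_H\times c_{H'}}{(c_H\times c_{H'})\cdot n_H}
\]
for any bump $\phi$. This leaves the axial components unchanged. It adds $\mathcal M_{c_H}\phi$ to $m_H$ and $-\mathcal M_{c_{H'}}\phi$ to $m_{H'}$. Using the faces of $G$, we first achieve $\int m_H=0$ for all neighbors $H$. Then $\int m_G=0$ as well.

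Finally, let $H$ be $G$ or one of its neighbors. By (M2), write $-m_H=\sum_k(\mathcal M_{c_H}\phi_k)'$ with bumps $\phi_k$ on faces of $H$. If $\phi_k$ lies on the face shared with $H'$, (N1) gives a tangent vector $\tau$ with $\tau\cdot c_H=1$ and $\tau\cdot c_{H'}=0$. We add the field above with $\phi=\partial_\tau\phi_k$. By (M3), these additions remove $m_H$ and change no other defect. All grains involved lie in $N_2(G)$.
\end{proof}

To make the defect vanish near the vertices, we use a divergence-free cut-off. Let $U$ be smooth with $\dv U=0$, and let $z\in\R^3$. Put
\begin{gather*}
r(x):=U(z)+\tfrac12(\nabla U(z)-\nabla U(z)^t)(x-z),\qquad v:=U-r,\\
\Psi(x):=\int_0^1t\,v(z+t(x-z))\times(x-z)\,dt .
\end{gather*}
Then $\curl\Psi=v$. For a cut-off $\zeta$ supported in a ball around $z$, the field
\begin{equation}\label{eq:cut}
U-\curl(\zeta\Psi)=(1-\zeta)U+\zeta r-\nabla\zeta\times\Psi
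\end{equation}
is divergence-free. Its strain vanishes in the interior of $\{\zeta=1\}$. It coincides with $U$ if $e(U)=0$ on the ball.

\begin{proof}[Proof of Theorem \ref{thm:2}]
Apply \eqref{eq:cut} to $U=Ax$ in a periodic family of disjoint balls around the vertices, and call the result $\tilde u$. Let $w_G$ be the corrector from Proposition \ref{prop:corr} for $g=B_G:e(\tilde u)$. Choose these correctors for the grains of one period and translate them. Then $u:=\tilde u-\sum_Gw_G$ has the required properties.
\end{proof}

\subsection{Proof of the Third Result}

In a random polycrystal the constants of Proposition \ref{prop:corr} are unbounded. We therefore first construct a smooth displacement which is rigid wherever they are large, so that no correction is needed there. The bad regions are sorted by scale with the sparse-set method of G\'acs, in a form close to that of \cite{DRS}. Logarithmic cut-offs keep the total amplification of the strain finite.

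\begin{lem}\label{lem:islands}
For each $\ell\in\mathbb N$ there are $p>0$ and constants $C_j$ with the following property. Let $X\subset\Z^3$ be a random set with $\mathbb P(z\in X)\leq p$ for all $z$. Assume that its restrictions to any two sets at distance greater than $\ell$ are independent. Then, almost surely, for each $A\in\Sym_0$ there is a smooth divergence-free $\bar u$ such that
\begin{itemize}
\item $e(\bar u)=0$ on $B_{10}(z)$ for every $z\in X$,
\item $|e(\bar u)|\leq C_1|A|$, and $|D^j\bar u|\leq C_j|A|$ for all $j\geq2$,
\item $\bar u(x)=Ax+O(|x|^{1/3})$ as $|x|\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1:} \emph{Sorting by scale.} Fix a large $\alpha_0\geq2\ell$, and put $\beta_k:=\alpha_k^{5/4}$ and $\alpha_{k+1}:=8\beta_k$. Let $X_0:=X$ and
\[
X_{k+1}:=\{z\in X_k:\ \alpha_k<|z-z'|\leq\beta_k\text{ for some }z'\in X_k\}.
\]
The event $\{z\in X_k\}$ depends only on $X$ within distance $\sum_{j<k}\beta_j\leq\alpha_k/4$ of $z$. So these events are independent for $|z-z'|>\alpha_k$, and $p_k:=\sup_z\mathbb P(z\in X_k)$ satisfies
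\[
p_{k+1}\leq27\beta_k^3p_k^2 .
\]
Take $p:=\beta_0^{-10}$. For large $\alpha_0$ we have $27\beta_k^{-17}\leq\beta_{k+1}^{-10}$, so $p_k\leq\beta_k^{-10}$ by induction. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:BC}
X_k\cap B_{\beta_k^3}(0)=\emptyset\qquad\text{for all large }k.
\end{equation}
In particular, $\bigcap_kX_k=\emptyset$.

Let $Z_k$ be a maximal subset of $X_k\setminus X_{k+1}$ with mutual distances greater than $\alpha_k$. If $z\in Z_k$ and $y\in X_k$, then either $|y-z|\leq\alpha_k$ or $|y-z|>\beta_k$. Hence the balls $B_{\beta_k/2}(z)$, $z\in Z_k$, are disjoint.

\textbf{Step 2:} \emph{One scale.} For $m\geq2$ put
\[
\|U\|_{m,k}:=\max\Big\{\sup|e(U)|,\ \max_{2\leq j\leq m}\alpha_k^{j-1}\sup|D^jU|\Big\}.
\]
Let $\varepsilon_k:=1/\log(\beta_k/4\alpha_k)$. This sequence is summable, because $\log\alpha_k$ grows geometrically.

Around each $z\in Z_k$, choose a cut-off $0\leq\zeta\leq1$ which is a smooth function of $\varepsilon_k\log(\varrho/2\alpha_k)$, where $\varrho:=|x-z|$. We can arrange that $\zeta=1$ for $\varrho\leq2\alpha_k$, that $\zeta=0$ for $\varrho\geq\beta_k/2$, and that
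\[
|D^j\zeta|\leq C_j\varepsilon_k\varrho^{-j}\qquad(j\geq1).
\]
Given a smooth divergence-free field $U_{k+1}$, apply \eqref{eq:cut} at all $z\in Z_k$ and call the result $U_k$.

Write $N:=\|U_{k+1}\|_{m,k+1}$. For $\varrho\leq\beta_k\leq\alpha_{k+1}$ and $0\leq j\leq m$, the fields $v$ and $\Psi$ in \eqref{eq:cut} satisfy
\[
|D^jv|\leq C_mN\varrho^{1-j},\qquad|D^j\Psi|\leq C_mN\varrho^{2-j}.
\]
Therefore
\begin{align*}
e(U_k)&=(1-\zeta)e(U_{k+1})+O(\varepsilon_kN),\\
D^jU_k&=(1-\zeta)D^jU_{k+1}+O(\varepsilon_kN\varrho^{1-j})\qquad(2\leq j\leq m).
\end{align*}
The error terms contain a derivative of $\zeta$, so they vanish for $\varrho\leq2\alpha_k$. We conclude that
\begin{equation}\label{eq:step}
\|U_k\|_{m,k}\leq(1+C_m\varepsilon_k)\|U_{k+1}\|_{m,k+1},\qquad|U_k-U_{k+1}|\leq C\beta_k\|U_{k+1}\|_{2,k+1}.
\end{equation}

\textbf{Step 3:} \emph{All scales.} Fix $J\in\mathbb N$, start from $U_J:=Ax$, and descend to $U_0$. By \eqref{eq:step} and the summability of $\varepsilon_k$, we have $\|U_k\|_{m,k}\leq C_m|A|$, uniformly in $k$ and $J$.

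By downward induction, $e(U_k)=0$ on $B_{10}(y)$ for every $y\in X_k\setminus X_J$. Indeed, if $y$ is within $\alpha_k$ of some $z\in Z_k$, then $B_{10}(y)\subset B_{2\alpha_k}(z)$. Otherwise $y\in X_{k+1}$, by maximality of $Z_k$. In that case $y$ is farther than $\beta_k$ from every point of $Z_k$, so $U_k=U_{k+1}$ on $B_{10}(y)$.

By \eqref{eq:BC}, for large $k$ the $k$-th step changes the field at $x$ only if $|x|\geq\beta_k^3/2$. Summing the second estimate in \eqref{eq:step} gives
\[
|U_0(x)-Ax|\leq C'|A|(1+|x|^{1/3}),
\]
where $C'$ is random but independent of $J$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally with all derivatives as $J\to\infty$. Since $\bigcap_JX_J=\emptyset$, the limit $\bar u$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Almost surely, the Poisson--Voronoi tessellation is locally finite and face-to-face, with bounded cells and three cells around each edge \cite{M}. The polycrystal is almost surely non-degenerate.

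\textbf{Step 1:} \emph{Good blocks.} For a vertex $y$, let $\rho_y$ be the minimum of $1$ and a quarter of its distance to the nearest other vertex. For a grain $G$, consider those $g$ which vanish in a neighborhood of the closed balls $\overline B_{\rho_y/4}(y)$ around its vertices. Let $M_G$ be the least $M$ for which the conclusion of Proposition \ref{prop:corr} holds for all such $g$.

Then $M_G<\infty$ almost surely. The nearby grains and the radii $\rho_y$ depend continuously on the Poisson points, and the conclusion with a given $M$ passes to limits by the Arzel\`a--Ascoli theorem. So $M_G$ is lower semicontinuous in the points and orientations, and in particular measurable.

Fix $L\geq4$ and $M\in\mathbb N$. The balls $B_L(Lz)$, $z\in\Z^3$, cover $\R^3$. Call $z$ \emph{good} if
\begin{itemize}
\item[(i)] every ball of radius $L$ with center in $B_{30L}(Lz)$ contains a Poisson point, and
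\item[(ii)] at most $M$ grains meet $B_L(Lz)$, each of them has $M_G\leq M$, and $\rho_y\geq1/M$ for every vertex $y\in B_L(Lz)$.
\end{itemize}
Under (i), the grains meeting $B_{20L}(Lz)$ have diameter at most $2L$ and are determined by the Poisson points in $B_{31L}(Lz)$. In particular, $N_2(G)\subset\overline B_{7L}(Lz)$ for each grain $G$ in (ii).

So the set $X$ of bad sites satisfies the independence assumption of Lemma \ref{lem:islands} with $\ell=62$. Choosing first $L$ and then $M$ large, we achieve $\mathbb P(z\in X)\leq p$. These choices are deterministic, and the constants below depend on them.

\textbf{Step 2:} \emph{Removing the bad blocks and the vertices.} Rescale the field of Lemma \ref{lem:islands} by $L$. This gives a smooth divergence-free $\bar u$ with the same kind of bounds, and with $e(\bar u)=0$ on $B_{10L}(Lz)$ for all bad $z$.

Apply \eqref{eq:cut} in the disjoint balls $B_{\rho_y}(y)$ around all vertices, with $\zeta=1$ on $B_{\rho_y/2}(y)$. Call the result $\tilde u$. If $\bar u$ is changed near $y$, then its strain does not vanish on $B_1(y)$. So $y\in B_L(Lz)$ for a good $z$, and $\rho_y\geq1/M$. Hence
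\[
|\tilde u-\bar u|\leq C|A|,\qquad|D^je(\tilde u)|\leq C_j|A|\quad(j\geq0).
\]
Moreover, $e(\tilde u)$ vanishes on all balls $B_{\rho_y/2}(y)$, and on $B_{9L}(Lz)$ for all bad $z$.

\textbf{Step 3:} \emph{Correction.} Put $g_G:=B_G:e(\tilde u)$. If $g_G=0$ in $G$, let $w_G:=0$. Otherwise $G$ meets $B_L(Lz)$ for some good $z$. Then there is a corrector $w_G$ for $g_G$, supported in $\overline B_{7L}(Lz)$, with
\[
|w_G|+|\nabla w_G|\leq M\|g_G\|_{C^M}\leq C|A|.
\]
At most $M$ grains are associated with each good site, so the supports overlap at most $CM$ times. The map
\[
u:=\tilde u-\sum_Gw_G
\]
is locally Lipschitz and divergence-free, and $B_G:e(u)=0$ in every grain $G$. It satisfies $|e(u)|\leq C|A|$ and $|u-\bar u|\leq C|A|$. This proves (1).

\textbf{Step 4:} \emph{Stress-free states.} By the second derivative bound in Proposition \ref{prop:corr}, $u$ is $C^1$ in each open grain. If $|A|<\rho/C$, its strain in $G$ lies in the relative interior of $\conv(R_GKR_G^t)$. Lemma \ref{lem:ci} gives $v_G\in H^1_0(G;\R^3)$ with $|v_G|\leq1$ and $e(u+v_G)\in R_GKR_G^t$ a.e.\ in $G$. The map $u+\sum_Gv_G$ proves (2).
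\end{proof}

\end{document}
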